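# Statistical inference in short logit panels with heterogeneous slopes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how many periods are needed to estimate a common slope at the parametric rate in a logit panel where each of $N$ units has unrestricted coefficients on $k$ real-valued regressors. The conditional likelihood is generically uninformative in this model, and the available bias corrections need $T$ to grow like a power of $N$. We show that the right order is $T\asymp\log\log N$ when the regressor of interest has idiosyncratic variation. Our estimator conditions on orbits of *approximate polyads* and removes what remains of the fixed effects by a polynomial projection inside each orbit. Its bias is doubly exponentially small in $T$. For $T\ge Ck\log\log N$, it is $\sqrt{NT}$-consistent and asymptotically normal, with no asymptotic bias. For $T\le k\log\log N$, there are designs on which no estimator converges uniformly at a polynomial rate.

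## 1 Introduction

Panels of binary decisions usually follow many units for few periods. Units differ in their baseline propensities, and also in their responses to prices, income or aggregate shocks. This leads to the model

$$
\mathbb P(Y_{it}=1\mid X_i,w_i,A_i)=\Lambda(\beta_\star X_{it}+w_{it}^\top A_i),\qquad i\le N,\ t\le T, \tag{1}
$$

where $\Lambda$ is the logistic distribution function, the loadings $w_{it}\in\mathbb R^k$ are observed, and the $A_i\in\mathbb R^k$ are fixed effects.

In the linear analogue of (1), $k+1$ periods suffice (Chamberlain, 1992). In the logit with $w_{it}=1$, two periods suffice (Rasch, 1960). Dano, Honoré and Weidner (2025) extend the conditioning argument to loadings that are orthogonal to some nonzero vector in $\{-1,0,1\}^T$. Generic real loadings admit no such vector. The sufficient statistic then determines every outcome, and conditioning on it leaves nothing to estimate from. To our knowledge, it has been open how long the panel must be for the incidental parameter problem to disappear in this case.

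In this paper, we settle the question up to a constant factor in $T$. For fixed $k$ and $T$ larger than a constant, we construct an estimator with error

$$
O_{\mathbb P}\Big((NT)^{-1/2}+\exp(-e^{cT/k})\Big).
$$

We also show that an error of $\exp(-e^{CT/k})$ is unavoidable. Hence order $\log\log N$ periods are necessary and sufficient for inference at the parametric rate. The upper bound allows arbitrary loadings and unbounded fixed effects.

We start from the Polyads estimator of Resende, Lecué, Wilner and Choné (2025) for multi-way networks. They group outcomes into small orbits, generated by signed moves that preserve the sufficient statistics of the fixed effects, and sum the resulting conditional losses. Model (1) generically has no exact move, so we change the construction in two ways. First, we use moves that preserve the sufficient statistic approximately. Inside an orbit, the fixed effects then enter through a factor close to one. Second, this factor is the exponential of a $k$-dimensional statistic, so we cancel its Taylor polynomial of degree $D$ by projection. The main technical result is that $D$ can be exponentially large in $T$ while most of the information about $\beta_\star$ survives.

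This study is connected to three strands of the literature.

First, large-$T$ bias corrections give valid inference when $T\gg N^{1/3}$ (Hahn and Newey, 2004; see Fernández-Val and Lee, 2013, for heterogeneous coefficients). Corrections of higher order reduce the exponent (Dhaene and Jochmans, 2015; Bonhomme, Jochmans and Weidner, 2024). Outside panels, Chang and Kuchibhotla (2026) debias smooth functionals with a little more than $\log^2 n$ observations per parameter.

Second, our projection is a version of the projected score of Waterman and Lindsay (1996), and is related to exact and approximate functional differencing (Bonhomme, 2012; Dhaene and Weidner, 2023). These are the closest methods. Working inside orbits lets us avoid estimating the fixed effects and control the variance at very high orders. Approximate conditioning itself appears in Honoré and Kyriazidou (2000) and Barber and Janson (2022).

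Third, identified sets in short binary panels are often numerically tiny (Honoré and Tamer, 2006), and bounds on average effects can shrink exponentially in $T$ (Chernozhukov, Fernández-Val, Hahn and Newey, 2013). For the slope in (1), we find a doubly exponential rate.

The proofs borrow three further ideas. Bounding the information about a correlation by the length of a message, after splitting off an independent component, comes from Hadar, Liu, Polyanskiy and Shayevitz (2019). Obtaining a short message by counting patterns on a random sample comes from Kremer, Nisan and Ron (1999). The lower bound perturbs the mixing distribution, as in Chamberlain (2010).

The results have limits. They concern the static logit, and the regressor of interest must vary idiosyncratically. The constants in the two thresholds do not match. We report no experiments and make no claim about particular sample sizes.

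Section 2 states the model, Section 3 builds the estimator, Section 4 gives the main results, and Section 5 discusses computation. Appendix A bounds the information loss, and Appendix B contains the remaining proofs.

## 2 Model assumptions

We use a formulation slightly more general than (1). There are $n$ observations $(X_t,Y_t)$ with $Y_t\in\{0,1\}$. They are partitioned into $B$ blocks of at most $L$ observations, where $L\ge3$ and $B\le 4n/L$. Block $b$ comes with a known real matrix $W_b$, with one row per observation and $r\ge1$ columns. Fix $\bar\beta\ge1$ and $c_0>0$.

**Assumption 1.** The pairs $(X_t,Y_t)$ are independent, $|X_t|\le1$, $|\beta_\star|\le\bar\beta$, and

$$
\mathbb P(Y_t=1\mid X_t=x)=\mu_t(x):=\Lambda(\beta_\star x+\theta_t).
$$

For each block $b$, the vector $(\theta_t)_{t\in b}$ lies in the column space of $W_b$.

The laws of the $X_t$ are unknown and may depend arbitrarily on $t$ and on the fixed effects. Put $\omega_t=\mu_t(1-\mu_t)$ and

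$$
m_t=\frac{\mathbb E[\omega_t(X_t)X_t]}{\mathbb E[\omega_t(X_t)]},\qquad
\mathcal I=\sum_t\mathbb E\big[\omega_t(X_t)(X_t-m_t)^2\big].
$$

**Assumption 2.** $\mathcal I\ge c_0n$.

This holds for some $c_0$ if a fixed fraction of the observations have $|\theta_t|$ bounded and $\operatorname{Var}X_t$ bounded away from zero. The other fixed effects are unrestricted.

**Example 1 (Heterogeneous slopes).** In (1), $n=NT$. For $L\le T$, cut the periods of each unit into $\lceil T/L\rceil$ blocks. Then $r=k$. Further regressors with common coefficients can be appended to $w_{it}$.

**Example 2 (Two-way model).** Let $\theta_{ij}=w_{ij}^\top A_i+v_{ij}^\top A'_j$ with $w_{ij},v_{ij}\in\mathbb R^k$. This covers panels with time effects and bipartite networks with node-specific slopes. Cut the array into rectangles with sides between $m$ and $2m$. Then $L=4m^2$ and $r=4km$.

**Remark 1.** Our results hold along arbitrary sequences of models, so they can be applied conditionally on latent variables. Assumptions 1 and 2 are then needed only conditionally. For instance, a strictly exogenous Markov regressor has independent coordinates given its values in even periods.

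Below, $C$ denotes constants that depend only on $\bar\beta$ and $c_0$.

## 3 Estimation of the common slope via approximate polyads

Until Definition 2, we work in one block of size $\ell\le L$ and drop its index.

We use the following bound (Warren, 1968, in the form given by Alon, 1995). If $s\ge r$, then $s$ real polynomials of degree at most $d\ge1$ in $r$ variables realize at most $(8eds/r)^r$ sign vectors in $\{-,0,+\}^s$. Padding the family if necessary, for every $s\ge1$ the number of sign vectors is at most

$$
(22ds)^r. \tag{2}
$$

### 3.1 Approximate polyads and their orbits

Rounding $W^\top y$ is not enough when the fixed effects are unbounded. We first set aside the coordinates on which they could be very large.

Let $\epsilon=1/(4L)$ and $\phi(u)=-\log(u+\epsilon)-\log(1-u+\epsilon)$. For $y\in\{0,1\}^\ell$, let $u(y)$ be the unique minimizer of $\sum_t\phi(u_t)$ over

$$
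\{u\in[0,1]^\ell:\ W^\top u=W^\top y\}.
$$

Set $I_+=\{t:u_t(y)>1-\epsilon\}$ and $I_-=\{t:u_t(y)<\epsilon\}$, and let $I_0$ contain the other indices. For every index set $I$, fix a matrix $U_I$ whose columns form an orthonormal basis of the column space of $W_I$, the submatrix with rows in $I$.

**Definition 1.** Two outcomes belong to the same **orbit** if they have the same sets $I_+,I_-$ and the same integer vector $\lfloor 4L^7U_{I_0}^\top y_{I_0}\rfloor$. Their difference is an **approximate polyad**. We write $\mathcal O$ for the orbit of the observed outcome $Y$, and

$$
\Delta=\max_{y,y'\in\mathcal O}\theta^\top(y-y').
$$

The partition into orbits depends only on $W$ and $L$.

**Proposition 1.** *There are at most $L^{15r}$ orbits. Under Assumption 1, $\mathbb E\,e^{L^4\Delta}\le C$.*

*Proof.* Write $u=u(y)$. The constraints are affine, so there is a multiplier $\vartheta$ in the column space of $W$ such that

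$$
\vartheta_t=\phi'(u_t)\ \text{ if }0<u_t<1,\qquad
\vartheta_t\le\phi'(0)\ \text{ if }u_t=0,\qquad
\vartheta_t\ge\phi'(1)\ \text{ if }u_t=1.
$$

The function $\phi'(u)=(1-u+\epsilon)^{-1}-(u+\epsilon)^{-1}$ is strictly increasing, and $\phi'(1-\epsilon)=-\phi'(\epsilon)=2L-1$. Hence $I_\pm=\{t:\pm\vartheta_t>2L-1\}$. By (2), there are at most $(44L)^r$ pairs $(I_+,I_-)$. The rounded vector has at most $r$ coordinates, each taking at most $10L^{7.5}$ values. The number of orbits is thus at most $(440L^{8.5})^r\le L^{15r}$.

Next we show that $y=1$ on $I_+$ and $y=0$ on $I_-$. We have $\sum_t\vartheta_t(u_t-y_t)=0$, and every term is at least $-1$. Indeed, if $y_t=0$ and $u_t>0$, then $\vartheta_t\ge\phi'(u_t)\ge-1/(u_t+\epsilon)$, and the case $y_t=1$ is symmetric. An index in $I_+$ with $y_t=0$, or in $I_-$ with $y_t=1$, would contribute more than $(2L-1)(1-\epsilon)>L-1$. This is impossible.

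Members of an orbit therefore agree outside $I_0$. Since $\theta_{I_0}$ lies in the span of $U_{I_0}$,

$$
\Delta\le\|\theta_{I_0}\|_2\,\frac{\sqrt L}{4L^7}.
$$

Let $f_t=(1-Y_t)\theta_t^++Y_t\theta_t^-$ and $f=\sum_tf_t=\sum_t\theta_t^+-\theta^\top Y$. With $u=u(Y)$, we have $\theta^\top Y=\theta^\top u$, so

$$
f=\sum_t\big[(1-u_t)\theta_t^++u_t\theta_t^-\big]\ge\epsilon\|\theta_{I_0}\|_1.
$$

Thus $L^4\Delta\le f/L$. Finally, $f_t\in\{0,|\theta_t|\}$ and $\mathbb P(f_t\ne0)\le e^{\bar\beta-|\theta_t|}$. Therefore

$$
\mathbb E\,e^{f_t/L}\le1+\frac{e^{\bar\beta}}L|\theta_t|e^{-|\theta_t|/2}\le1+\frac{e^{\bar\beta}}L.
$$

By independence, $\mathbb E\,e^{f/L}\le\exp(e^{\bar\beta})$. ∎

### 3.2 A projected score on orbits and the associated estimator

Let $g(y)=X^\top y$. Let $Q_\beta$ be the probability on $\mathcal O$ proportional to $e^{\beta g(y)}$, and write $Q_\beta(h)$ for the mean of a function $h$. The true law of $Y$ given $(X,\mathcal O)$ is proportional to $e^{\beta_\star g(y)+\theta^\top y}$. The oscillation of $g$ is at most $L$, so

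$$
\left|\log\frac{\mathbb P(Y=y\mid X,\mathcal O)}{Q_\beta(y)}\right|\le\Delta+L|\beta-\beta_\star|,\qquad y\in\mathcal O. \tag{3}
$$

Conditioning thus removes most of the dependence on $\theta$. The remainder can still accumulate over blocks, and we now cancel it to high order.

Let $\mathcal P_d$ be the space of restrictions to $\mathcal O$ of polynomials of degree at most $d$ in $W^\top y$. Let $\Pi_\beta$ be the orthogonal projection onto $\mathcal P_d$ in $L^2(Q_\beta)$, and set

$$
R_\beta=g-\Pi_\beta g.
$$

Dots denote derivatives in $\beta$.

**Lemma 1.** *The $L^2(Q_\beta)$ norms of $R_\beta$, $\dot R_\beta$ and $\ddot R_\beta$ are at most $L$, $L^2$ and $3L^3$. Moreover, $Q_\beta(\dot R_\beta)=-Q_\beta(R_\beta^2)$.*

*Proof.* The space $\mathcal P_d$ does not depend on $\beta$, so it contains $\dot R_\beta$ and $\ddot R_\beta$. Differentiating the normal equations $\sum_{y\in\mathcal O}e^{\beta g(y)}R_\beta(y)P(y)=0$, for $P\in\mathcal P_d$, gives

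$$
\dot R_\beta=-\Pi_\beta(gR_\beta),\qquad \ddot R_\beta=-\Pi_\beta(g^2R_\beta+2g\dot R_\beta).
$$

The norm bounds follow from $|g|\le L$. Since $1\in\mathcal P_d$, we have $Q_\beta(\dot R_\beta)=-Q_\beta(gR_\beta)=-Q_\beta(R_\beta^2)$. ∎

**Lemma 2.** *Under Assumption 1, $|\mathbb E R_{\beta_\star}(Y)|\le CL^{-3}e^{-d}$ for every $d\ge0$.*

*Proof.* Put $h(y)=\theta^\top y-\min_{y'\in\mathcal O}\theta^\top y'\in[0,\Delta]$, and omit the subscript $\beta_\star$. Then

$$
\mathbb E[R(Y)\mid X,\mathcal O]=\frac{Q(Re^h)}{Q(e^h)},\qquad Q(e^h)\ge1.
$$

The function $h$ is affine in $W^\top y$. Hence $\sum_{j\le d}h^j/j!$ belongs to $\mathcal P_d$ and is orthogonal to $R$. By Taylor's theorem and the inequality $s^{d+1}/(d+1)!\le e^s$ at $s=L^4\Delta/2$,

$$
\big|\mathbb E[R(Y)\mid X,\mathcal O]\big|\le L\,\frac{\Delta^{d+1}e^\Delta}{(d+1)!}\le L\,(2L^{-4})^{d+1}e^{L^4\Delta}.
$$

Apply Proposition 1 and $2L^{-4}\le e^{-1}$. ∎

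Summing over blocks, let $\Psi_d(\beta)=\sum_bR_{b,\beta}(Y_b)$. The function $-\Psi_0$ is the derivative of the convex loss $-\sum_b\log Q_{b,\beta}(Y_b)$, which is the analogue of the Polyads loss.

**Definition 2.** Fix an integer $D\ge1$. Let $\tilde\beta$ be the zero of $\Psi_0$. The estimator $\hat\beta$ is the zero of $\Psi_D$ in $[\tilde\beta-L^{-3},\tilde\beta+L^{-3}]$, and $\hat V=-\Psi_D'(\hat\beta)$. If either zero fails to exist or to be unique, set $\hat\beta=0$ and $\hat V=1$.

## 4 Large sample properties

### 4.1 Rate of convergence and asymptotic normality

The cost of eliminating the fixed effects is governed by

$$
\eta=\frac{r\log(LD)}{L}.
$$

The bias decays exponentially in $D$, while $\eta$ grows only logarithmically in $D$. This is the source of the double logarithm.

**Theorem 1.** *There is $c_1>0$, depending only on $\bar\beta$ and $c_0$, with the following property. Consider any sequence of models satisfying Assumptions 1 and 2, with $n\to\infty$, $L=o(\log n)$ and $\eta\le c_1$.*

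*(i) We have $|\hat\beta-\beta_\star|\le Ce^{-D}+O_{\mathbb P}(n^{-1/2})$.*

*(ii) If $D\ge\log n$, then $\hat V\ge c_0n/4$ with probability tending to one, and*

$$
\sqrt{\hat V}\,(\hat\beta-\beta_\star)\xrightarrow{d}\mathcal N(0,1).
$$

*(iii) If also $\eta\to0$, then $\hat V\ge(1-o_{\mathbb P}(1))\,\mathcal I$.*

The proof is in Appendix B.1 and rests on the information bound of Appendix A. The quantity $1/\mathcal I$ is the usual semiparametric variance bound for a partially linear logit. It equals the Cramér–Rao bound of model (1) whenever $m_{it}$ is linear in $w_{it}$ within each unit.

**Corollary 1.** *In Example 1, fix $k$, let $N\to\infty$, and grant Assumptions 1 and 2. Suppose $T\ge T_0$, a constant depending on $k,\bar\beta,c_0$. With $c=c_1/2$, choose*

$$
L=\min\{T,\lceil\sqrt{\log n}\,\rceil\},\qquad D=\min\{\lceil\log n\rceil,\lceil e^{cL/k}\rceil\}.
$$

*Then*

$$
|\hat\beta-\beta_\star|\le C\exp(-e^{cT/k})+O_{\mathbb P}\big((NT)^{-1/2}\big).
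$$

*The conclusion of Theorem 1(ii) holds if $T\ge(2k/c)\log\log N$. The conclusion of (iii) holds if $T/\log\log N\to\infty$.*

*Proof.* For $L\ge T_0$, we have $k\log(LD)\le k\log(2L)+cL\le c_1L$, so Theorem 1 applies.

If $L=\lceil\sqrt{\log n}\,\rceil$, then $D=\lceil\log n\rceil$ for large $n$. Otherwise $L=T$, and $e^{-D}\le n^{-1}+\exp(-e^{cT/k})$. This gives the rate.

In the second case, $\log n\le2\log N$ for large $N$. The condition $T\ge(2k/c)\log\log N$ gives $e^{cT/k}\ge(\log N)^2$, so again $D=\lceil\log n\rceil$. Finally, $\eta=O(\log\log n/L)$ tends to zero when $T/\log\log N\to\infty$. ∎

In Example 2, $\eta=k\log(4m^2D)/m$. For fixed $k$, all of Theorem 1 therefore applies as soon as both dimensions of the array are of larger order than $\log\log n$.

### 4.2 The double logarithm is necessary

**Theorem 2.** *Let $c_0\le1/20$, $k\le T$, $\tau=\lceil T/k\rceil$ and $\delta=\exp(-C_2\tau^22^\tau)$, where $C_2$ is a large absolute constant. There are loadings in (1) such that, for every $N$ and every estimator $\check\beta$,*

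$$
\sup\ \mathbb P\big(|\check\beta-\beta_\star|\ge\delta/2\big)\ge\tfrac12.
$$

*The supremum is over models satisfying Assumptions 1 and 2 with $A_i\in[0,1]^k$. In particular, if $T\le k\log\log N$, then $\delta=N^{-o(1)}$.*

The proof is in Appendix B.2.

**Remark 2.** Suppose units are drawn independently from a population, and the assumptions hold conditionally on the draws. Letting $N\to\infty$ at fixed $T\ge T_0$ in Corollary 1 bounds the diameter of the identified set by $2C\exp(-e^{cT/k})$. The proof of Theorem 2 gives a population whose identified set contains both $0$ and $\delta$. For fixed $k$, the worst-case diameter is therefore $\exp(-e^{\Theta(T)})$.

## 5 Computational implementation

The orbits of a block are found by solving at most $2^L$ convex programs in at most $L$ variables. This is done once, and the result is shared by blocks with the same loadings.

The space $\mathcal P_D$ is spanned by at most $(D+1)^r\le e^{\eta L}$ monomials. One evaluation of $\Psi_D$ and its derivative thus consists of $O(B)$ weighted least squares fits of size $e^{O(L)}$. Since $L=o(\log n)$, it takes $n^{1+o(1)}$ arithmetic operations. Appendix B.1 shows that, with probability tending to one, both estimating functions are monotone on the relevant intervals, so bisection applies. This count assumes exact arithmetic, and we have not studied numerical conditioning.

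## Appendix A. Information loss

Throughout this appendix, $\beta=\beta_\star$. For $d\in\{0,D\}$, let $V_d=\sum_b\mathbb E R_b(Y_b)^2$, where the projection is onto $\mathcal P_d$.

**Proposition 2.** *Under Assumption 1, if $\eta\le1$, then*

$$
\mathcal I-Cn\eta^{1/6}\le V_d\le Cn.
$$

Counting dimensions does not prove this. The dimension of $\mathcal P_D$ can far exceed $L$, so that space could in principle contain every linear function of $y$. We count sign patterns instead.

Fix a block and define

$$
G=\sum_t(X_t-m_t)\big(Y_t-\mu_t(X_t)\big),\qquad H=\sum_tX_t\big(Y_t-\mu_t(X_t)\big).
$$

Both are sums of independent, centered, bounded variables, so their $L^4$ norms are at most $C\sqrt L$. By the definition of $m_t$, we have $\mathbb E[HG]=\mathbb EG^2$. This is the contribution of the block to $\mathcal I$.

**Lemma 3.** *Let $\eta\le1$, and let $F(x,y)$ be measurable with $\mathbb EF(X,Y)^2\le CL$. Suppose that, for each $x$, the function $F(x,\cdot)$ agrees on each orbit with a polynomial of degree at most $D$ in $W^\top y$. Then*

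$$
|\mathbb E[G\,F(X,Y)]|\le CL\eta^{1/6}.
$$

*Proof.* **Step 1: discretization.** Put $\lambda=\eta^{-1/3}$ and $K=\lceil\lambda\sqrt L\rceil$. Since $\eta\ge1/L$, we have $K\le2L$. Let $\bar F$ be $\lfloor F\rfloor$ clipped to $[-K,K]$. Then $|F-\bar F|\le1+|F|\mathbf 1\{|F|>K\}$. The inequalities of Hölder and Chebyshev give

$$
|\mathbb E[G(F-\bar F)]|\le\mathbb E|G|+\|G\|_4\|F\|_2\,\mathbb P(|F|>K)^{1/4}\le C\sqrt L+CL\lambda^{-1/2}. \tag{4}
$$

**Step 2: an independent component.** Write $p_t(y\mid x)=\mathbb P(Y_t=y\mid X_t=x)$ and $q_t=\mu_t(0)$. The derivatives of $\log\Lambda$ and $\log\Lambda'$ are bounded by one in absolute value. Hence

$$
p_t(y\mid x)\ge e^{-\bar\beta}p_t(y\mid0),\qquad\omega_t(x)\le e^{\bar\beta}\omega_t(0).
$$

We can therefore generate the data as follows. Draw independent $J_t\sim\mathrm{Bernoulli}(e^{-\bar\beta})$, independently of $X$. If $J_t=1$, draw $Y_t$ from $p_t(\cdot\mid0)$. Otherwise draw it from the law proportional to $p_t(\cdot\mid X_t)-e^{-\bar\beta}p_t(\cdot\mid0)$.

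Define

$$
a_t(x)=e^{\bar\beta}(x-m_t)\,\frac{\omega_t(x)}{\omega_t(0)}.
$$

Then $\mathbb Ea_t(X_t)=0$ and $|a_t|\le\bar a:=2e^{2\bar\beta}$. Using $p_t(y\mid x)(y-\mu_t(x))=(2y-1)\omega_t(x)$ at both $0$ and $X_t$, we find

$$
\mathbb E\big[J_ta_t(X_t)(Y_t-q_t)\mid X,Y\big]
=\frac{e^{-\bar\beta}p_t(Y_t\mid0)}{p_t(Y_t\mid X_t)}\,a_t(X_t)(Y_t-q_t)
=(X_t-m_t)\big(Y_t-\mu_t(X_t)\big).
$$

With $\mathcal J=\{t:J_t=1\}$, it follows that

$$
\mathbb E[G\bar F]=\mathbb E\Big[\bar F(X,Y)\sum_{t\in\mathcal J}a_t(X_t)(Y_t-q_t)\Big]. \tag{5}
$$

From now on, condition on $\mathcal J$ and on $(X_t)_{t\notin\mathcal J}$. The vector $\xi=(X_t)_{t\in\mathcal J}$ keeps its product law and is independent of $Y$. The variables $Y_t$, $t\in\mathcal J$, are independent with means $q_t$. Write $\bar F(\xi,y)$ for $\bar F(X,y)$, and set $a(\xi)=(a_t(\xi_t))_{t\in\mathcal J}$.

**Step 3: a short message.** Draw copies $\xi^1,\dots,\xi^L$ of $\xi$, independent of each other and of $Y$. Set

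$$
Z(y)=\frac1L\sum_{j=1}^La(\xi^j)\,\bar F(\xi^j,y).
$$

The conditional version of the right side of (5) equals $\mathbb E\langle(Y-q)_{\mathcal J},Z(Y)\rangle$.

For each unit vector $v$, the variable $\langle v,a(\xi)\rangle$ has second moment at most $\bar a^2$. By Cauchy–Schwarz, $\|\mathbb EZ(y)\|\le\bar aK$ for every fixed $y$. Also $\|a(\xi)\|^2\le L\bar a^2$, so the total variance of $Z(y)$ is at most $\bar a^2K^2$. Thus

$$
\mathbb E\|Z(Y)\|^2\le2\bar a^2K^2. \tag{6}
$$

Now fix the copies. On each orbit, $Z(y)$ is determined by the signs of $F(\xi^j,y)-s$, for $j\le L$ and integers $|s|\le K$. These are at most $5L^2$ polynomials of degree at most $D$ in the $r$ variables $W^\top y$. By (2) and Proposition 1, $Z(Y)$ takes at most $M$ values, where

$$
M=L^{15r}(110DL^2)^r,\qquad\log M\le C\eta L.
$$

**Step 4: entropy.** Keep the copies fixed, write $Z=Z(Y)$, and let $\mathsf I$ denote mutual information. Pinsker's inequality and the independence of the $Y_t$ give

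$$
\sum_{t\in\mathcal J}\mathbb E\big(\mathbb E[Y_t\mid Z]-q_t\big)^2
\le\frac12\sum_{t\in\mathcal J}\mathsf I(Y_t;Z)
\le\frac12\,\mathsf I(Y_{\mathcal J};Z)\le\frac12\log M.
$$

In $\mathbb E\langle(Y-q)_{\mathcal J},Z\rangle$, we may replace $Y$ by $\mathbb E[Y\mid Z]$. Apply Cauchy–Schwarz, average over the copies using (6), and remove the conditioning. This yields

$$
|\mathbb E[G\bar F]|\le\bar aK\sqrt{\log M}\le CL\lambda\sqrt\eta.
$$

Combine this with (4), noting that $\lambda^{-1/2}=\lambda\sqrt\eta=\eta^{1/6}$ and $L^{-1/2}\le\eta^{1/6}$. ∎

*Proof of Proposition 2.* Regard $H$ as a function of $y$. It differs from $g$ by a term that does not depend on $y$, so $R=H-F$ with $F=\Pi H$.

Both $Q(R^2)$ and $Q(F^2)$ are at most $Q(H^2)$. Applying (3) twice, and then Proposition 1, gives

$$
\max\{\mathbb ER^2,\mathbb EF^2\}\le\mathbb E[e^{2\Delta}H^2]\le(\mathbb Ee^{4\Delta})^{1/2}\|H\|_4^2\le CL.
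$$

Since $BL\le4n$, this proves the upper bound.

Lemma 3 applies to $F$, and gives $\mathbb E[RG]\ge\mathbb EG^2-CL\eta^{1/6}$. Summing over blocks and using Cauchy–Schwarz,

$$
\mathcal I-Cn\eta^{1/6}\le\sqrt{V_d\,\mathcal I}\le\frac{V_d+\mathcal I}2.
$$

This proves the lower bound. ∎

## Appendix B. Proofs of main results

### B.1 Proof of Theorem 1

Let $d\in\{0,D\}$ and $\rho=L^{-3}$. By Proposition 2, we can choose $c_1$ so that $V_d\ge c_0n/2$. Since $L\ge1/\eta\ge1/c_1$, decreasing $c_1$ also makes $L$ larger than any required constant.

**The derivative.** By (3), Lemma 1 and Proposition 1, for $|\beta-\beta_\star|\le2\rho$,

$$
\mathbb E\dot R_\beta(Y)^2\le CL^4,\qquad\mathbb E\ddot R_\beta(Y)^2\le CL^6.
$$

The variables $S_b=\int_{\beta_\star-2\rho}^{\beta_\star+2\rho}|\ddot R_{b,\beta}(Y_b)|\,d\beta$ are independent, and $\mathbb ES_b^2\le C\rho^2L^6=C$. Since $B\ge n/L\to\infty$, Chebyshev's inequality gives $\sum_bS_b\le CB$ with probability tending to one.

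At $\beta_\star$, inequality (3) and the identity in Lemma 1 give

$$
|\mathbb E\dot R(Y)+\mathbb ER(Y)^2|\le2L^2\,\mathbb E(e^\Delta-1)\le CL^{-2},
$$

where we used $e^\Delta-1\le L^{-4}e^{L^4\Delta}$. So $\Psi_d'(\beta_\star)+V_d$ has mean at most $CB$ in absolute value, and variance at most $CBL^4=o(B^2)$. With probability tending to one, therefore,

$$
\sup_{|\beta-\beta_\star|\le2\rho}|\Psi_d'(\beta)+V_d|\le\frac{Cn}L\le\frac{V_d}2. \tag{7}
$$

**The zeros.** Lemma 2 and $\operatorname{Var}\Psi_d(\beta_\star)\le V_d\le Cn$ give

$$
\frac{2|\Psi_d(\beta_\star)|}{V_d}\le CL^{-4}e^{-d}+O_{\mathbb P}(n^{-1/2}). \tag{8}
$$

For $L$ large, the right side is below $\rho/2$ with probability tending to one. By (7), $\Psi_d$ then has exactly one zero within $2\rho$ of $\beta_\star$. Its distance from $\beta_\star$ is at most the left side of (8).

The function $\Psi_0$ is nonincreasing on $\mathbb R$, so for $d=0$ this zero is $\tilde\beta$. The interval $[\tilde\beta-\rho,\tilde\beta+\rho]$ thus contains $[\beta_\star-\rho/2,\beta_\star+\rho/2]$ and lies within $2\rho$ of $\beta_\star$. Hence, for $d=D$, the zero is $\hat\beta$. This proves (i).

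**The limit law.** Suppose $D\ge\log n$. Then $\eta\le c_1$ forces $L\to\infty$. By (7) and the mean value theorem,

$$
\hat V/V_D\xrightarrow{\mathbb P}1,\qquad
\hat\beta-\beta_\star=(1+o_{\mathbb P}(1))\,\Psi_D(\beta_\star)/V_D.
$$

By Lemma 2, $\Psi_D(\beta_\star)$ has mean $O(1)$ and variance $V_D-o(1)$. Its summands are independent.

Every point of an orbit has $Q_{\beta_\star}$-mass at least $(2e^{\bar\beta})^{-L}$. By Lemma 1, each summand is thus bounded by $L(2e^{\bar\beta})^{L/2}=n^{o(1)}$. Since $V_D\ge c_0n/2$, Lindeberg's theorem proves (ii). Part (iii) follows from Proposition 2 and Assumption 2. ∎

### B.2 Proof of Theorem 2

Divide the periods into $k$ groups of at most $\tau$ periods. In the $s$-th period of group $j$, set $w_{it}=(1+2^{-s})e_j$, where $e_j$ is the $j$-th coordinate vector. Each pair of a unit and a group then has its own scalar fixed effect $\alpha$. We treat a group of length $\tau$; shorter groups are handled in the same way.

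Let $X_s\in\{-1,1\}$ with $\mathbb P(X_s=1)=\pi_s\in\{1/4,3/4\}$, and write $B_\pi$ for the product law. For $\alpha\in[0,1]$ and $|\beta|\le1$, each observation contributes at least $\frac34\Lambda'(2.5)>1/20$ to $\mathcal I$. So both assumptions hold.

**Point masses as signed mixtures.** The integer

$$
\kappa(y)=2^\tau\sum_{s\le\tau}(1+2^{-s})y_s
$$

lies between $0$ and $M=(\tau+1)2^\tau$. It determines $y$, through the binary digits of the fractional part of $2^{-\tau}\kappa(y)$. At $\beta=0$, the law of $Y$ is

$$
P_\alpha(y)=z^{\kappa(y)}/\mathcal Z(\alpha),\qquad z=e^{\alpha2^{-\tau}},\qquad\mathcal Z(\alpha)\le6^\tau.
$$

Choose $\alpha_0,\dots,\alpha_M\in[0,1]$ so that $z_j=1+j2^{-\tau}/M$. Let $\mathcal L_j$ be the Lagrange polynomials for these nodes. Their coefficients are at most $(3M2^\tau)^M$ in absolute value.

Fix an outcome $y^0$. For $m\le M$, we have $\sum_jz_j^m\mathcal L_j(z)=z^m$. Let $\gamma_j$ be $\mathcal Z(\alpha_j)$ times the coefficient of $z^{\kappa(y^0)}$ in $\mathcal L_j$. Comparing coefficients gives

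$$
\sum_j\gamma_jP_{\alpha_j}(y)=\mathbf 1\{y=y^0\},\qquad
\sum_j|\gamma_j|\le K_\tau:=(M+1)6^\tau(3M2^\tau)^M.
$$

A point mass on $\{-1,1\}$ is a combination of the two allowed laws with coefficients $3/2$ and $-1/2$. Taking products, every signed measure $\sigma$ on the pairs $(x,y)$ can be written as

$$
\sigma=\sum_{\pi,j}\zeta(\pi,j)\,B_\pi\otimes P_{\alpha_j},\qquad\|\zeta\|_1\le2^\tau K_\tau\|\sigma\|_1. \tag{9}
$$

**Two equivalent populations.** Let $\nu$ be uniform on the $2^\tau(M+1)$ pairs $(\pi,j)$. Let $p_\beta$ be the law of $(X,Y)$ when the slope is $\beta$ and $(\pi,j)\sim\nu$. Since $\Lambda'\le1/4$, we have $\|p_\delta-p_0\|_1\le\tau\delta$.

Apply (9) to $\sigma=p_\delta-p_0$. The coefficients $\zeta$ sum to zero, because $\sigma$ has total mass zero. Since $\log K_\tau=O(\tau^22^\tau)$, a large enough $C_2$ ensures that

$$
\|\zeta\|_1\le2^\tau K_\tau\tau\delta\le\frac1{2^\tau(M+1)}.
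$$

Thus $\nu+\zeta$ is a probability distribution. With slope $0$, it generates exactly the law $p_\delta$.

Draw $(\pi,j)$ independently for every unit and group. The full sample has the same law under slope $\delta$ with mixing distribution $\nu$ as under slope $0$ with mixing distribution $\nu+\zeta$.

The events $\{|\check\beta|<\delta/2\}$ and $\{|\check\beta-\delta|<\delta/2\}$ are disjoint, so one of them has probability at most $1/2$ under this common law. The claimed bound then holds for some model in the support of the corresponding mixture.

Finally, $T\le k\log\log N$ gives $2^\tau\le2(\log N)^{\log2}$. Hence $\tau^22^\tau=o(\log N)$ and $\delta=N^{-o(1)}$. ∎
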